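\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\widetilde}
\newcommand{\Mbar}{\overline{M}}

\begin{document}

\title{The optimal negativity of curves on blown-up toric surfaces}
\author{Claude}
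\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be an irreducible complex Laurent polynomial in two variables with a zero of multiplicity $m$ in the torus. We prove that twice the area of its Newton polygon is at least $m^2-\frac13m-\frac43\sqrt m$. For every odd prime $p$ we construct an example with $m=\frac34(p^2-1)$ in which it equals $m^2-\frac13m$. Thus the coefficient $\frac13$ is optimal.

It follows that negative curves on toric surfaces blown up at one general point have unbounded genus and unbounded negativity. We also obtain extremal divisors of arbitrarily large irregularity on the spaces $\Mbar_{0,N}$.

The proofs use torsion multi-sections of the Legendre family and a logarithmic Bogomolov--Miyaoka--Yau inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

The birational geometry of a toric surface blown up at a general point is governed by its negative curves. These curves enter the study of symbolic Rees algebras of space monomial curves \cite{Cut91,KM09} and of effective divisors on $\Mbar_{0,N}$ \cite{CT15,CLTU23}.

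They have an elementary description. Let $T=(\C^*)^2$ and $e=(1,1)$. For an irreducible $f\in\C[x^{\pm1},y^{\pm1}]$, let $m(f)$ be its multiplicity at $e$, let $\vol(f)$ be twice the area of its Newton polygon $\Delta(f)$, and put
\[
\nu(f)=m(f)^2-\vol(f).
\]
Compactify $T$ to a toric surface adapted to $\Delta(f)$ and blow up $e$. The strict transform of $\{f=0\}$ then has self-intersection $-\nu(f)$. When $\nu(f)>0$, the curve is called an \emph{intrinsic negative curve} \cite{LU21}. The basic numerical problem about these curves is the following.

\begin{question}\label{ques}
Are the genus and the self-intersection of intrinsic negative curves bounded? If not, how large can $\nu(f)$ be in terms of $m(f)$?
\end{question}

Kurano and Matsuoka \cite{KM09} found sporadic negative curves by computer, and Kurano \cite{Kur22} proved that negative curves are rational in many cases. Infinite families were constructed by Gonz\'alez-Anaya, Gonz\'alez and Karu \cite{GGK19,GGK21} and by Laface and Ugaglia \cite{LU21}. We know of no earlier family in characteristic zero along which the genus or $\nu(f)$ is unbounded. The difficulty is that a count of parameters produces only rational $(-1)$-curves. Every other negative curve requires linear dependences among the conditions imposed at $e$.

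In the other direction, the standard bound is the following consequence of the genus formula (see Lemma~\ref{lem:adj}).

\begin{proposition}\label{prop:classical}
Every irreducible Laurent polynomial $f$ satisfies $\nu(f)\le m(f)$.
\end{proposition}

\begin{remark}
The torus moves $e$ to any point of $T$. Hence Proposition~\ref{prop:classical} is also a case of the inequality $C^2\ge m(m-1)$ of Ein and Lazarsfeld \cite{EL93} for moving families of curves with a point of multiplicity $m$. See also \cite{Xu95}.
\end{remark}

In this article we answer Question~\ref{ques}, with the optimal leading constant.

\subsection{Main Results}

\begin{theorem}\label{thm:main}
As $f$ runs over the irreducible complex Laurent polynomials in two variables,
\[
\limsup_{m(f)\to\infty}\frac{\nu(f)}{m(f)}=\frac13 .
\]
Moreover, there are intrinsic negative curves of arbitrarily large geometric genus.
\end{theorem}

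Equivalently, $m(f)\le\sqrt{\vol(f)}+\frac16+o(1)$ as $m(f)\to\infty$, and $\frac16$ cannot be lowered.

The upper bound holds for any number of points. For a finite nonempty set $S\subset T$, put
\[
m_S(f)=\sum_{a\in S}\mult_af,\qquad
\nu_S(f)=\sum_{a\in S}(\mult_af)^2-\vol(f).
\]

\begin{theorem}\label{thm:upper}
Let $f$ be an irreducible Laurent polynomial and let $S\subset T$ have $r\ge1$ elements. If $\nu_S(f)\ge0$, then
\[
3\nu_S(f)\le m_S(f)+4\sqrt{r\,\nu_S(f)}.
\]
In all cases, $\nu_S(f)\le\frac13m_S(f)+\frac43\sqrt{r\,m_S(f)}$.
\end{theorem}

Theorem~\ref{thm:upper} is a short deduction from the inequality of Miyaoka \cite{Miy08}, in the logarithmic form due to Sabatino \cite{Sab22}. Miyaoka's inequality was applied to negative curves in a similar way in \cite{BHK13}. The main point of this article is that the resulting constant is attained.

For an odd prime $p$, let $\psi_p(s,t)\in\Z[s,t]$ be the $p$-th division polynomial of the Legendre curve $\eta^2=s(s-1)(s-t)$. Its roots in $s$ are the abscissae of the points of order $p$.

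\begin{theorem}\label{thm:lower}
Let $p$ be an odd prime and $n=(p^2-1)/4$. Then
\[
f_p(x,y)=(y-1)^{2n}(y-x)^{n}\,\psi_p\!\left(\frac{y-x}{y-1},\ \frac{y(1-x)}{y-x}\right)
\]
belongs to $\Z[x,y]$ and is irreducible in $\C[x^{\pm1},y^{\pm1}]$. It has the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\theenumi)}
\item $m(f_p)=3n$ and $\vol(f_p)=9n^2-n$. Hence $\nu(f_p)=n=\frac13m(f_p)$.
\item The strict transform of $\{f_p=0\}$ is a smooth curve of genus $(p-3)^2/4$.
\item For distinct odd primes $p$ and $q$, the only common zero of $f_p$ and $f_q$ in $T$ is $e$.
\end{enumerate}
\end{theorem}

The curve in (2) is the modular curve $X_1(2,2p)$. Pulling back by isogenies of $T$ shows that the constant $\frac13$ in Theorem~\ref{thm:upper} is optimal for every $r$ (see Corollary~\ref{cor:multi}).

\begin{example}
We have $\psi_3=3s^4-4(1+t)s^3+6ts^2-t^2$. The polynomial $f_3$ has multiplicity $6$ at $e$. Its Newton polygon has vertices
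\[
(5,0),\ (6,0),\ (5,2),\ (2,6),\ (0,3),\ (0,2),
\]
so $\vol(f_3)=34$. This gives a rational $(-2)$-curve. The primes $5$ and $7$ give a $(-6)$-curve of genus $1$ and a $(-12)$-curve of genus $4$.
\end{example}

In Section~\ref{sec:app} we deduce asymptotically sharp bounds for the number of dependent conditions imposed at $e$ and for Seshadri constants. We also prove the following.

\begin{theorem}\label{thm:moduli}
For every odd prime $p$, the cone of effective $\Q$-divisor classes of $\Mbar_{0,8p+2}$ has an extremal ray spanned by a prime divisor birational to $X_1(2,2p)\times\PP^{8p-3}$.
\end{theorem}

\begin{remark}
The toric surface in Theorem~\ref{thm:lower} depends on $p$. Our results therefore do not decide the bounded negativity conjecture, which concerns one fixed surface. We also do not know whether the error term in Theorem~\ref{thm:upper} can be replaced by a constant depending only on $r$.
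\end{remark}

\subsection{Ideas of proofs}

Most of the work lies in Theorem~\ref{thm:lower}. A torsion multi-section of an elliptic surface is everywhere transverse to the smooth fibers. Its logarithmic normal bundle is thus dual to the Hodge bundle, and has negative degree. To turn this degree into a self-intersection number, one must blow up the nodes of the singular fibers many times. These blow-ups were studied by Burgos Gil, Kramer and K\"uhn \cite{BKK16}. The extremality of torsion sections for inequalities of Bogomolov--Miyaoka--Yau type goes back to Livn\'e \cite{Liv81}. What we add is a system of torus coordinates in which all these blow-ups become toric.

\medskip
\noindent\textbf{Step 1.} Modulo $\pm1$, the Legendre family is birational to $\PP^1\times\PP^1$ with coordinates $(s,t)$. The lines $s=0,1,\infty$ and $t=0,1,\infty$ form a grid with nine crossings. The torsion multi-sections are singular only at the three diagonal crossings. We read off their branches from the Tate parametrization.

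\medskip
\noindent\textbf{Step 2.} We blow up three \emph{other} crossings, namely $(1,0)$, $(\infty,1)$ and $(0,\infty)$. The six lines become a hexagon whose corners include the three diagonal crossings. The curve of bidegree $(1,1)$ through the three centers becomes a $(-1)$-curve. Contracting it gives a toric surface with the hexagon as boundary, and the contracted curve goes to $e$. The torus coordinates are
\[
x=s(1-t),\qquad y=\frac{st}{s-1}.
\]

\medskip
\noindent\textbf{Step 3.} The divisors of $x$ and $y$ on a torsion multi-section determine both its Newton polygon and its multiplicity at $e$. The polygon is a triangle with three caps attached, and we compute its area exactly.

\subsection{Notations and Terminology}

We work over $\C$, except in Example~\ref{ex:charp}. The \emph{normalized area} of a polygon is twice its Euclidean area. The topological Euler characteristic is written $\chi$.

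For an irreducible Laurent polynomial $f$, let $Z(f)$ be the smooth projective model of $\{f=0\}\subset T$, and let $g(f)$ be its genus. For $z\in Z(f)$, put
\[
w(z)=(\ord_zx,\ \ord_zy)\in\Z^2 .
\]
The point $z$ maps to $T$ exactly when $w(z)=0$. Let $b(f)$ be the number of points with $w(z)\ne0$. The vectors $w(z)$ sum to zero and are not all zero, so $b(f)\ge2$.

\section{Preliminaries}

\subsection{Newton polygons and toric surfaces}\label{sec:toric}

Let $f$ be irreducible, with Newton polygon $\Delta$. A smooth projective toric surface $X\supset T$ is \emph{adapted} to $\Delta$ if the rays of its fan include the inner normals of all edges of $\Delta$. If $\Delta$ is a segment, we require both of its normals. Fix such an $X$. Let $D=\sum_vD_v$ be its boundary, where $v$ runs over the primitive generators of the rays, and let $C\subset X$ be the closure of $\{f=0\}$.

We use the following standard facts \cite{Ful93}. The divisor $D$ has simple normal crossings and $K_X+D\sim0$. The curve $C$ contains no torus-fixed point, and
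\[
C^2=\vol(f),\qquad C\cdot D_v=\ell_v,
\]
where $\ell_v$ is the lattice length of the face of $\Delta$ on which $v$ is minimal. We write $\beta(f)=\sum_v\ell_v=C\cdot D$.

The next lemma is the usual way of recovering a Newton polygon from a parametrization. See for example \cite{DS10}.

\begin{lemma}\label{lem:polygon}
Place the nonzero vectors $w(z)$, $z\in Z(f)$, end to end in the cyclic order of their directions. The resulting closed path bounds a convex polygon congruent to $\Delta$.
\end{lemma}

\begin{proof}
Suppose that $z$ maps to $D_v$. Since $C$ avoids the fixed points, the image of $z$ lies on no other component of $D$. Hence $w(z)=k_zv$, where $k_z>0$ is the multiplicity at $z$ of the pullback of $D_v$. Summing over the points above $D_v$ gives $(C\cdot D_v)v=\ell_vv$. This is the edge vector of $\Delta$ with inner normal $v$, turned through a right angle.
\end{proof}

Let $S\subset T$ have $r\ge1$ elements. Let $Y\to X$ be the blow-up of $S$, let $E$ be the sum of the exceptional curves, and let $\wt C$ be the strict transform of $C$. We regard $D$ as a divisor on $Y$. Then $K_Y+D\sim E$, and therefore
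\begin{equation}\label{eq:numbers}
\wt C^2=-\nu_S(f),\quad (K_Y+D)\cdot\wt C=m_S(f),\quad (K_Y+D)^2=-r,\quad \chi(Y\setminus D)=r.
\end{equation}

\begin{lemma}\label{lem:adj}
We have
\[
0\le 2g(f)-2+b(f)\le m_S(f)-\nu_S(f).
\]
If the second inequality is an equality, then $\wt C$ is smooth and $\beta(f)=b(f)$.
\end{lemma}

\begin{proof}
The first inequality holds because $b(f)\ge2$. Adjunction and \eqref{eq:numbers} give
\[
2p_a(\wt C)-2+\beta(f)=(K_Y+D+\wt C)\cdot\wt C=m_S(f)-\nu_S(f).
\]
Now $b(f)\le\beta(f)$ and $g(f)\le p_a(\wt C)$. The latter is an equality only if $\wt C$ is smooth.
\end{proof}

\begin{lemma}\label{lem:rigid}
Suppose that $\nu(f)>0$, and let $k\ge1$. If a nonzero Laurent polynomial $F$ satisfies $\Delta(F)\subset k\Delta$ and $\mult_eF\ge k\,m(f)$, then $F$ is a constant multiple of $f^k$.
\end{lemma}

\begin{proof}
Take $S=\{e\}$. The hypotheses say that $F/f^k$ has no pole along $D$ or $E$, so it is a section of $\mathcal O_Y(k\wt C)$. Since $\wt C$ is irreducible and $\wt C^2<0$, the only such sections are constants.
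\end{proof}

\subsection{The logarithmic Miyaoka inequality}

The following theorem is due to Miyaoka \cite{Miy08} when $D=0$, and to Sabatino in general. It places no restriction on the singularities of the curve.

\begin{theorem}[{\cite[Theorem 1.1]{Sab22}}]\label{thm:BMY}
Let $Y$ be a smooth complex projective surface, and let $D$ be a simple normal crossing divisor such that $K_Y+D$ is $\Q$-effective. Let $\Gamma\not\subset D$ be an irreducible curve, and let $\Gamma^\circ$ be the normalization of $\Gamma\setminus D$. For every real $\alpha\in[0,1]$,
\begin{multline*}
\frac{\alpha^2}{2}\Bigl(\Gamma^2+3(K_Y+D)\cdot\Gamma+3\chi(\Gamma^\circ)\Bigr)
-2\alpha\Bigl((K_Y+D)\cdot\Gamma+\frac32\chi(\Gamma^\circ)\Bigr)\\
+3\chi(Y\setminus D)-(K_Y+D)^2\ \ge\ 0 .
\end{multline*}
\end{theorem}

\subsection{Torsion multi-sections of the Legendre family}\label{sec:legendre}

Fix an odd prime $p$, and put
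\[
h=\frac{p-1}{2},\qquad n=h(h+1)=\frac{p^2-1}{4}.
\]
Let $\mathcal E$ be the elliptic curve $\eta^2=s(s-1)(s-t)$ over $B=\PP^1_t\setminus\{0,1,\infty\}$. The curve
\[
Z_p^\circ=(\mathcal E[p]\setminus\{0\})/\{\pm1\}
\]
is finite \'etale over $B$ of degree $(p^2-1)/2=2n$. In a suitable basis, the monodromy group of $\mathcal E$ contains
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\-2&1\end{smallmatrix}\right)$.
Their reductions generate $\mathrm{SL}_2(\mathbb F_p)$, so $Z_p^\circ$ is connected. Its smooth compactification $Z_p$ is the modular curve $X_1(2,2p)$.

A point of an elliptic curve is determined up to sign by its abscissa. Hence $\C(Z_p)=\C(s,t)$. The points with $s\in\{0,1,\infty\}$ are killed by $2$, so
\begin{equation}\label{eq:units}
s,\ s-1,\ t,\ t-1\quad\text{are units on }Z_p^\circ .
\end{equation}

Let $\Lambda$ be the following list of $2h$ pairs $(a,c)$:
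\[
(1,0)\ \text{repeated $h$ times},\qquad (p,2),\ (p,4),\ \dots,\ (p,2h).
\]
Each pair satisfies $0\le c<a$, and
\begin{equation}\label{eq:sum}
\sum_{(a,c)\in\Lambda}(a,c)=\bigl(h(p+1),\,h(h+1)\bigr)=(2n,n).
\end{equation}

The next lemma is a classical computation with the Tate curve. The analogous computation for $X_1(N)$ can be found in \cite{vHS21}.

\begin{lemma}\label{lem:cusps}
Above each of $t=0,1,\infty$ the curve $Z_p$ has $2h$ points. They can be indexed by $\Lambda$ so that the orders of vanishing at the point indexed by $(a,c)$ are as follows:
\[
\begin{array}{c|cccc}
 & \ord t & \ord(t-1) & \ord s & \ord(s-1)\\ \hline
t=0 & a & 0 & c & 0\\
t=1 & 0 & a & 0 & c\\
t=\infty & -a & -a & c-a & c-a
\end{array}
\]
\end{lemma}

\begin{proof}
Let $K=\C((t))$, and extend its valuation to $\overline K$ with $v(t)=1$. The Legendre equation is minimal over $\C[[t]]$. Its discriminant has valuation $2$, and its reduction is a nodal cubic with node at $s=0$. By \cite[Chapter V]{Sil94}, the curve $\mathcal E_K$ is a Tate curve, with a Galois-equivariant isomorphism $\mathcal E(\overline K)\simeq\overline K^*/q^{\Z}$ and $v(q)=2$. The abscissa on the Tate model is
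\[
\xi(u)=\sum_{i\in\Z}\frac{q^iu}{(1-q^iu)^2}-2\sum_{i\ge1}\frac{iq^i}{1-q^i}.
\]
Both models are minimal, so $s=\gamma\xi+\gamma'$ with $\gamma\in\C[[t]]^*$ and $\gamma'\in\C[[t]]$. The node of the reduced Tate model is at $\xi=0$. Hence $v(\gamma')\ge1$.

Let $\zeta$ be a primitive $p$-th root of unity. Up to sign, the points of order $p$ are represented by
\[
u=\zeta^j\quad(1\le j\le h),\qquad u=\zeta^jq^{k/p}\quad(0\le j<p,\ 1\le k\le h).
\]
The points of $Z_p$ above $t=0$ correspond to the Galois orbits in this list, and the ramification index is the size of the orbit.

Each $u=\zeta^j$ is fixed by Galois. It reduces to a point of order $p$ in the smooth locus of the nodal cubic. On that cubic, the values $s=0,1,\infty$ give the node, the point of order $2$ and the origin. Thus $\ord s=\ord(s-1)=0$. This accounts for the $h$ pairs $(1,0)$.

For fixed $k$, the elements $u=\zeta^jq^{k/p}$ form one orbit of size $p$, and $0<v(u)=2k/p<1$. In the series for $\xi(u)$, the term $u/(1-u)^2$ has valuation $v(u)$. Every other term has valuation at least $2-v(u)>1$. Hence $v(s)=2k/p$. At the corresponding point of $Z_p$ we get $\ord t=p$, $\ord s=2k$ and $\ord(s-1)=0$. This proves the first row.

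The involutions $(s,t)\mapsto(1-s,1-t)$ and $(s,t)\mapsto(s/t,1/t)$ come from isomorphisms between fibers of $\mathcal E$, so they are automorphisms of $Z_p$. The first one turns the first row into the second. The second one shows that above $t=\infty$ we have $\ord(1/t)=a$ and $\ord(s/t)=c$. Then $\ord s=c-a$ is negative, and so equals $\ord(s-1)$.
\end{proof}

\subsection{An area computation}

Suppose that $w_1,\dots,w_k\in\R^2$ lie in a strictly convex cone and are listed in counterclockwise order. Their \emph{cap} is the convex hull of the partial sums $0,\ w_1,\ w_1+w_2,\ \dots,\ w_1+\dots+w_k$.

\begin{lemma}\label{lem:cap}
For every $A\in\mathrm{GL}_2(\Z)$, the cap of the vectors $A\lambda$, $\lambda\in\Lambda$, has normalized area $n(2n-1)/3$.
\end{lemma}

\begin{proof}
Cut a cap into triangles with a vertex at $0$. Its normalized area is
\[
\sum_j\det(w_1+\dots+w_{j-1},\,w_j)=\sum_{i<j}|\det(w_i,w_j)|.
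\]
The right-hand side is independent of the ordering and invariant under $\mathrm{GL}_2(\Z)$. For the list $\Lambda$ it equals
\begin{align*}
\sum_{1\le l<k\le h}2p(k-l)+h\sum_{k=1}^h2k
&=\frac{p\,h(h^2-1)}{3}+h^2(h+1)\\
&=\frac n3\bigl((2h+1)(h-1)+3h\bigr)=\frac{n(2n-1)}{3}.\qedhere
\end{align*}
\end{proof}

\section{Proof of the main theorem}

We prove Theorem~\ref{thm:lower} first, then Theorem~\ref{thm:upper}.

\subsubsection*{Settings}

We keep the notation of Section~\ref{sec:legendre}. Define a morphism $\Phi:T\setminus\{e\}\to\PP^1_s\times\PP^1_t$ by
\[
s=[\,y-x:y-1\,],\qquad t=[\,y(1-x):y-x\,].
\]
It contracts the curves $x=1$, $y=1$ and $x=y$ to the points
\begin{equation}\label{eq:three}
(s,t)=(1,0),\quad(\infty,1),\quad(0,\infty),
\end{equation}
respectively. Let $U\subset T$ be the complement of these three curves. On $U$ we have
\[
s-1=\frac{1-x}{y-1},\qquad 1-t=\frac{x(y-1)}{y-x}.
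\]
Therefore
\begin{equation}\label{eq:xy}
x=s(1-t),\qquad y=\frac{st}{s-1},\qquad y-1=\frac{1-x}{s-1}.
\end{equation}
In particular, $\Phi|_U$ is an open immersion.

We use \eqref{eq:xy} to regard $x$ and $y$ as rational functions on $Z_p$. They are units on $Z_p^\circ$ by \eqref{eq:units}. At the remaining points, Lemma~\ref{lem:cusps} gives the vectors $w=(\ord x,\ord y)$ in the following table. Its last two columns follow from \eqref{eq:sum} and from $0\le c<a$.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
 & w\text{ at }(a,c)\in\Lambda & \text{sum of the }w & \text{generators of a cone containing the }w\\ \hline
t=0 & (c,\ a+c) & (n,\ 3n) & (1,2),\ (0,1)\\
t=1 & (a,\ -c) & (2n,\ -n) & (1,-1),\ (1,0)\\
t=\infty & (c-2a,\ -a) & (-3n,\ -2n) & (-2,-1),\ (-1,-1)
\end{array}
\end{equation}

\begin{lemma}\label{lem:irred}
The expression $f_p$ lies in $\Z[x,y]$ and is irreducible in $\C[x^{\pm1},y^{\pm1}]$. The functions \eqref{eq:xy} identify $Z_p$ with $Z(f_p)$.
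\end{lemma}

\begin{proof}
As a polynomial in $s$, the division polynomial $\psi_p$ has degree $2n$, constant leading coefficient $p$, and distinct roots. Since $Z_p^\circ$ is connected, $\psi_p$ is irreducible in $\C[s,t]$. It defines the image $\Gamma$ of $Z_p$ in $\PP^1\times\PP^1$. Its degree in $t$ is the degree of the function $s$ on $Z_p$, which is $\sum_\Lambda c=n$ by Lemma~\ref{lem:cusps}.

Thus $f_p$ is obtained by substituting the homogeneous coordinates of $\Phi$ into the bihomogenization of $\psi_p$. So $f_p\in\Z[x,y]$, and its divisor on $T\setminus\{e\}$ is $\Phi^*\Gamma$.

By Lemma~\ref{lem:cusps}, we have $s\ne1$ above $t=0$, $s\ne\infty$ above $t=1$, and $s=\infty$ above $t=\infty$. So $\Gamma$ avoids the points \eqref{eq:three}, and every component of $\Phi^*\Gamma$ meets $U$. By \eqref{eq:table}, the functions $x$, $y$ and $x/y$ are nonconstant on $Z_p$, so $\Gamma$ meets $\Phi(U)$. As $\Phi|_U$ is an open immersion, $\Phi^*\Gamma$ is a prime divisor birational to $\Gamma$.
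\end{proof}

\begin{proposition}\label{prop:mult}
We have $m(f_p)=3n$.
\end{proposition}

\begin{proof}
By \eqref{eq:table}, the poles of $x$ on $Z_p$ are the points above $t=\infty$, and $\deg x=3n$.

We claim that all zeros of $x-1$ lie in $Z_p^\circ$. Outside $Z_p^\circ$, the function $x$ has order zero only at the points above $t=0$ with $c=0$. At such a point $x=s$, and $s\ne1$ by Lemma~\ref{lem:cusps}. This proves the claim.

On $Z_p^\circ$ the function $s-1$ is a unit. By the last identity of \eqref{eq:xy}, we have $\ord_z(y-1)=\ord_z(x-1)$ at every zero $z$ of $x-1$. The multiplicity of a curve at a point is the sum of the multiplicities of its branches. Hence
\[
m(f_p)=\sum_{z\mapsto e}\min\{\ord_z(x-1),\ \ord_z(y-1)\}=\deg x=3n.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:vol}
We have $\vol(f_p)=9n^2-n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:polygon}, $\vol(f_p)$ is the normalized area of the convex polygon whose sides are the vectors $w$ of \eqref{eq:table}, in cyclic order. The three cones in the table meet pairwise only at the origin, so the vectors in each row are consecutive. The polygon is therefore the union, with disjoint interiors, of a triangle and three caps. The sides of the triangle are the three row sums, and the caps are those of the three rows.

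The triangle has normalized area
\[
\det\begin{pmatrix}2n&-n\\ n&3n\end{pmatrix}=7n^2 .
\]
The linear maps sending $(a,c)$ to $(c,a+c)$, to $(a,-c)$ and to $(c-2a,-a)$ have determinants $-1$, $-1$ and $1$. So Lemma~\ref{lem:cap} applies to each cap, and
\[
\vol(f_p)=7n^2+3\cdot\frac{n(2n-1)}{3}=9n^2-n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The first assertion is Lemma~\ref{lem:irred}, and (1) follows from Propositions~\ref{prop:mult} and~\ref{prop:vol}.

By \eqref{eq:table}, the points with $w\ne0$ are exactly the $6h$ points of $Z_p\setminus Z_p^\circ$. The cover $Z_p^\circ\to B$ is \'etale of degree $2n$, and $\chi(B)=-1$. Hence
\[
2g(f_p)-2+b(f_p)=2n=m(f_p)-\nu(f_p).
\]
By Lemma~\ref{lem:adj}, the strict transform is smooth and
\begin{equation}\label{eq:perimeter}
\beta(f_p)=b(f_p)=6h=3(p-1).
\end{equation}
Its genus is $n-3h+1=(h-1)^2=(p-3)^2/4$. This proves (2).

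Finally, let $(x,y)\ne e$ be a zero of $f_p$ in $T$. It is the image of a point of $Z_p^\circ$. Hence $(s,t)=\Phi(x,y)$ satisfies $t\in B$, and $s$ is the abscissa of a point of order $p$ on $\mathcal E_t$. So $(x,y)$ determines $p$, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Write $M=m_S(f)$, $\nu=\nu_S(f)$ and $\theta=2g(f)-2+b(f)$. If $\nu<0$ there is nothing to prove, so assume $\nu\ge0$.

Let $(Y,D)$ and $\wt C$ be as in Section~\ref{sec:toric}. The divisor $K_Y+D$ is linearly equivalent to the effective divisor $E$. The normalization of $\wt C\setminus D$ has Euler characteristic $-\theta$. By Theorem~\ref{thm:BMY} and \eqref{eq:numbers}, for all $\alpha\in[0,1]$,
\[
\frac{\alpha^2}{2}(-\nu+3M-3\theta)-2\alpha\Bigl(M-\frac32\theta\Bigr)+4r\ge0 .
\]
The coefficient of $\theta$ is $3\alpha-\frac32\alpha^2\ge0$. By Lemma~\ref{lem:adj}, the inequality remains true when $\theta$ is replaced by $M-\nu$. This gives
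\begin{equation}\label{eq:quadratic}
\alpha^2\nu-\alpha(3\nu-M)+4r\ge0 .
\end{equation}

If $\nu\ge4r$, take $\alpha=2\sqrt{r/\nu}$ in \eqref{eq:quadratic}. We obtain $3\nu-M\le4\sqrt{r\nu}$. If $\nu<4r$, then $2\nu\le4\sqrt{r\nu}$. Adding the inequality $\nu\le M$ of Lemma~\ref{lem:adj} gives the same conclusion. The last assertion of the theorem follows by using $\nu\le M$ under the square root.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:upper} with $S=\{e\}$ shows that the upper limit is at most $\frac13$. By Theorem~\ref{thm:lower}, we have $\nu(f_p)/m(f_p)=\frac13$ for every odd prime $p$, and both $m(f_p)$ and $g(f_p)$ tend to infinity with $p$.
\end{proof}

The following example, built from the graph of Frobenius, shows that Theorem~\ref{thm:main} is special to characteristic zero.

\begin{example}\label{ex:charp}
Work over an algebraically closed field of positive characteristic, and let $q$ be a power of the characteristic. Substituting $s=t^q$ in \eqref{eq:xy} gives a birational parametrization
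\[
x=t^q(1-t),\qquad y=\frac{t^{q+1}}{(t-1)^q}
\]
of a rational curve $\{f=0\}$. The vectors $w$ at $t=0,1,\infty$ are $(q,q+1)$, $(1,-q)$ and $(-q-1,-1)$. Lemma~\ref{lem:polygon} holds in any characteristic, and gives $\vol(f)=q^2+q+1$. The argument of Proposition~\ref{prop:mult} gives $m(f)=\deg x=q+1$. Thus $\nu(f)=m(f)-1$, and the coefficient $1$ in Proposition~\ref{prop:classical} is optimal in this setting.
\end{example}

\section{Applications to interpolation and effective cones}\label{sec:app}

We begin with several points.

\begin{corollary}\label{cor:multi}
For every $r\ge1$, there are a set $S\subset T$ of $r$ points and irreducible Laurent polynomials $f$ with $m_S(f)$ arbitrarily large and $\nu_S(f)=\frac13m_S(f)$.
\end{corollary}

\begin{proof}
Take $f=f_p(x^r,y)$ and $S=\{(\zeta,1):\zeta^r=1\}$. By \eqref{eq:table}, the function $x$ has a simple zero on $Z_p$, so adjoining $x^{1/r}$ to $\C(Z_p)$ gives an extension of degree $r$. Since $(x,y)\mapsto(x^r,y)$ is finite \'etale on $T$, it follows that $f$ is irreducible. It has multiplicity $3n$ at each point of $S$, and $\vol(f)=r\vol(f_p)$. Hence $m_S(f)=3rn$ and $\nu_S(f)=rn$.
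\end{proof}

Let $f$ define an intrinsic negative curve, and put $m=m(f)$. Vanishing to order $m$ at $e$ imposes $\binom{m+1}{2}$ linear conditions on the polynomials supported on $\Delta(f)$. By Lemma~\ref{lem:rigid}, the space of solutions is spanned by $f$. The number of independent relations among the conditions is therefore
\[
\delta(f)=\binom{m+1}{2}+1-\#\bigl(\Delta(f)\cap\Z^2\bigr).
\]

\begin{corollary}
Every intrinsic negative curve satisfies $\delta(f)\le\frac23m(f)+\frac23\sqrt{m(f)}$. On the other hand, $\delta(f_p)=\frac23m(f_p)-\frac32(p-1)$. Hence the upper limit of $\delta(f)/m(f)$ over intrinsic negative curves, as $m(f)\to\infty$, is $\frac23$.
\end{corollary}

\begin{proof}
Pick's formula gives $\#(\Delta(f)\cap\Z^2)=\frac12\vol(f)+\frac12\beta(f)+1$. Thus
\[
\delta(f)=\tfrac12\bigl(m(f)+\nu(f)-\beta(f)\bigr).
\]
Now apply Theorem~\ref{thm:upper}, Theorem~\ref{thm:lower} and \eqref{eq:perimeter}.
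\end{proof}

For an ample line bundle $L$ on a projective toric surface, the Seshadri constant $\varepsilon(L;e)$ is the infimum of $L\cdot\Gamma/\mult_e\Gamma$ over the irreducible curves $\Gamma$ through $e$.

\begin{corollary}
Let $L$ be an ample line bundle on a projective toric surface, and let $\Gamma$ be an irreducible curve of multiplicity $m\ge1$ at $e$. Then
\[
\Bigl(\frac{L\cdot\Gamma}{m}\Bigr)^2\ge L^2\Bigl(1-\frac1{3m}-\frac{4}{3m^{3/2}}\Bigr).
\]
For the polarized toric surface of the polygon $\Delta(f_p)$, and $m=m(f_p)$, we have
\[
\varepsilon(L;e)=m-\frac13,\qquad \varepsilon(L;e)^2=L^2\Bigl(1-\frac1{3m}\Bigr).
\]
The only curve computing this constant has geometric genus $(p-3)^2/4$.
\end{corollary}

\begin{proof}
Let $f$ define $\Gamma\cap T$. Pull $L$ back to a toric modification adapted to $\Delta(f)$. The Hodge index theorem gives $(L\cdot\Gamma)^2\ge L^2\vol(f)$, and Theorem~\ref{thm:upper} gives the first assertion.

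On the surface of $\Delta(f_p)$, the closure $C$ of $\{f_p=0\}$ belongs to $|L|$. So $L^2=\vol(f_p)=m^2-\frac13m$ and $L\cdot C/m=m-\frac13$. Any other irreducible curve $\Gamma$ through $e$ satisfies $L\cdot\Gamma=C\cdot\Gamma\ge m\mult_e\Gamma$.
\end{proof}

We finish with moduli spaces of pointed rational curves. The passage from blown-up toric surfaces to these spaces, by a projection of tori, is due to Castravet and Tevelev \cite{CT15}. See also \cite{CLTU23}.

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
Put $N=8p$. Place two of the marked points at $0$ and $\infty$, and call the others $z_1,\dots,z_N$. This identifies $M_{0,N+2}$ with the complement of the diagonals $z_i=z_j$ in the torus $\mathbb T=(\C^*)^N/\C^*$.

The boundary divisors of $\Mbar_{0,N+2}$ induce, among others, the following valuations on $\C(\mathbb T)$ (see \cite{Kap93,CT15}).
\begin{itemize}
\item The divisor on which $z_i$ and $z_j$ collide gives the order along the diagonal $z_i=z_j$.
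\item Let $I$ be a nonempty proper subset of $\{1,\dots,N\}$. The divisor on which the $z_i$ with $i\in I$ collide with $0$ gives the monomial valuation $v_I$ of the cocharacter $\mathbf 1_I$.
\item The divisor on which all the $z_i$ collide gives the multiplicity at the identity of $\mathbb T$.
\end{itemize}

Split $\{1,\dots,N\}$ into four sets $I_1,\dots,I_4$ of size $2p$, and define $\varphi:\mathbb T\to T$ by
\[
\varphi(z)=\left(\frac{\prod_{i\in I_1}z_i}{\prod_{i\in I_2}z_i},\ \frac{\prod_{i\in I_3}z_i}{\prod_{i\in I_4}z_i}\right).
\]
The induced map $\varphi_*$ on cocharacters is surjective. Hence $\mathbb T\simeq T\times(\C^*)^{N-3}$, with $\varphi$ the first projection. The Laurent polynomial $F=f_p\circ\varphi$ is therefore irreducible. Its zero set has multiplicity $3n>1$ at the identity, so it is not a diagonal. It determines a prime divisor $W\subset\Mbar_{0,N+2}$, birational to $Z_p\times\PP^{N-3}$.

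We claim that $h^0(\Mbar_{0,N+2},kW)=1$ for every $k\ge1$. By the list above, a nonzero section has the form $G/F^k$, where $G$ is a Laurent polynomial on $\mathbb T$ that has multiplicity at least $3nk$ at the identity and satisfies
\[
v_I(G)\ge k\,v_I(F)\quad\text{for all }I .
\]

Take $I=\{i,j\}$ with $(i,j)\in I_1\times I_2$ or $(i,j)\in I_3\times I_4$. Then $\varphi_*\mathbf 1_I=0$, and $\mathbf 1_{I^c}=-\mathbf 1_I$ as cocharacters of $\mathbb T$. So $v_I(F)=v_{I^c}(F)=0$, and every monomial of $G$ pairs to zero with $\mathbf 1_I$. These cocharacters generate $\ker\varphi_*$. Hence $G=G_0\circ\varphi$ for a Laurent polynomial $G_0$ on $T$, and $\mult_eG_0\ge3nk$.

Every vector $w$ in \eqref{eq:table} has coordinates of absolute value at most $2p$. It is therefore of the form $\varphi_*\mathbf 1_I$ for some nonempty proper subset $I$. These vectors give the inner normals of all edges of $\Delta(f_p)$, so $\Delta(G_0)\subset k\Delta(f_p)$. By Lemma~\ref{lem:rigid}, $G/F^k$ is constant. This proves the claim.

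Numerical and $\Q$-linear equivalence agree on $\Mbar_{0,N+2}$. If the class of $W$ is a sum of two effective $\Q$-divisor classes, the claim shows that both are multiples of $W$. Thus $W$ spans an extremal ray.
\end{proof}

\end{document}
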